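# ON THE DENSITY OF ×b-ORBITS FOR POLYNOMIAL IMAGES OF A ×a-INVARIANT MEASURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a,b\ge2$ be integers with $\ln a/\ln b$ irrational, and let $\mu$ be a non-atomic probability measure invariant under $x\mapsto ax \bmod 1$. We prove, with no assumption on the entropy of $\mu$, that for every non-constant real polynomial $P$ the sequence $b^mP(x)$ is dense modulo 1 for $\mu$-almost every $x$. The same holds for the vector $(x,x^2,\dots,x^k)$ in the $k$-dimensional torus. Thus there are numbers with a Sturmian expansion in base $a$ all of whose positive integer powers contain every word in base $b$. For an arbitrary irrational $x$, any given base-$b$ word occurs in $P(\{a^nx\})$ for all $n$ outside a set of Banach density zero.

## INTRODUCTION

Restrictions on the base-$a$ digits of a number are conveniently described by the map $Tx=\{ax\}$ of $[0,1)$, which we identify with $\mathbb T=\mathbb R/\mathbb Z$. A closed $T$-invariant subset of $\mathbb T$ is called an *$a$-set*, and a $T$-invariant Borel probability measure is called an *$a$-measure*. Throughout, $b$ is a second base and $\ln a/\ln b$ is irrational. Furstenberg (ref. 1) proved that the set

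$$\{a^nb^mx:\ n,m\ge0\}\tag{1}$$

is dense modulo 1 for every irrational $x$. He also conjectured (ref. 2) that the orbits $O_a(x)$, $O_b(x)$ of such an $x$ under the two multiplications satisfy

$$\dim\overline{O_a(x)}+\dim\overline{O_b(x)}\ge1 .\tag{2}$$

In particular, an irrational number with a very simple expansion in base $a$ should contain every word in base $b$.

Most of what is known in this direction requires positive entropy. Host's theorem (ref. 3), extended in refs. 4 and 5, says that almost every point for an ergodic $a$-measure of positive entropy is normal in base $b$. Hochman and Shmerkin (ref. 5) showed that this survives a nonlinear change of variable: $f(x)$ is almost surely normal in base $b$ for every $C^2$ diffeomorphism $f$. The theorems of Shmerkin and Wu (refs. 6, 7) give (2) outside a set of dimension zero. None of these results applies to Sturmian or substitution expansions. Obstructions to smooth maps between $a$-sets and $b$-sets, including certain sets of zero entropy, are found in ref. 8, but they do not produce dense orbits in zero entropy.

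Recently Hochman (ref. 9) proved that almost every point for a non-atomic ergodic $a$-measure has a dense $\times b$-orbit, even if the entropy is zero. His proof depends on the fact that the two multiplications commute. A change of variable destroys this property, and ref. 9 leaves the question open already for translations (Problem 1.7 there). So each of the two approaches needs an assumption of its own:

(i) the entropy is positive (ref. 5);

(ii) the variable is left unchanged (ref. 9).

We show that both assumptions can be dropped at once for polynomial changes of variable of any degree, with arbitrary real coefficients. We also obtain joint density for all the powers of $x$, and a polynomial form of (1) valid for every irrational $x$.

Several ideas in the proof are borrowed. Magnifying a small difference goes back to ref. 1, and its use to create entropy or dimension appears in refs. 9–12. Dense dilations of infinite sets were introduced by Glasner (ref. 13), and we detect them by second moments as in refs. 14, 15. Recent results on linear dilations of $a$-sets are in refs. 16, 17. Finding asymptotic points by conditioning on the past is standard in entropy theory (see ref. 18). The possible dependence between a point and the phase of its magnification is studied, for positive entropy, in ref. 5.

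The additional step needed for nonlinear maps is to follow a whole lattice of polynomials along the orbit. This turns $T$ into a linear skew product on a torus. We show that entropy in a single coordinate of degree one separates the values of all the given polynomials simultaneously.

## THE MAIN RESULT

A subset of $\mathbb T^k$ is *$\varepsilon$-dense* if it meets every open ball of radius $\varepsilon$. We call a set $E\subset[0,1)$ *frequented* if there is $\delta>0$ such that, for every $N$, infinitely many $x\in[0,1)$ satisfy

$$\#\{0\le j<N:\ T^jx\in E\}\ge\delta N .\tag{3}$$

Every infinite $a$-set is frequented. So is $\{T^nx:n\in S\}$ when $x$ is irrational and $S\subset\mathbb N$ has positive upper Banach density.

**Theorem.** Let $a,b\ge2$ be integers with $\ln a/\ln b$ irrational. Let $P=(P_1,\dots,P_k)$ consist of real polynomials of distinct positive degrees whose leading coefficients have rational ratios. Suppose that $E\subset[0,1)$ satisfies one of the following conditions:

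(a) $E$ is a Borel set and $\mu(E)>0$ for some non-atomic $a$-measure $\mu$;

(b) $k=1$ and $E$ is frequented.

Then for every $\varepsilon>0$ there is $m\ge0$ such that $b^mP(E)$ is $\varepsilon$-dense in $\mathbb T^k$. In particular, for every non-atomic $a$-measure $\mu$, the sequence $b^mP(x)$, $m\ge0$, is dense in $\mathbb T^k$ for $\mu$-almost every $x$.

The last assertion follows by taking for $E$ the set of those $x$ whose sequence avoids a fixed ball from a countable base. Note that for $k=1$ the only requirement on $P$ is that it be non-constant. Here are three further consequences.

1. For $\mu$-almost every $x$ and every $k$, any $k$ prescribed words occur at a common position in the base-$b$ expansions of $x,x^2,\dots,x^k$. This holds simultaneously in all bases $b$ independent of $a$. If $\mu$ is a Sturmian measure, these $x$ have only $n+1$ words of length $n$ in base $a$.

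2. An infinite minimal $a$-set carries a non-atomic $a$-measure of full support. It therefore contains a dense $G_\delta$ set of points $x$ for which $b^mP(x)$ is dense. The special case $P(x)=x-t$ is Problem 1.7 of ref. 9.

3. No non-constant polynomial maps an infinite $a$-set into a proper $b$-set modulo 1. Also, if $x$ is irrational, the integers $n$ for which the base-$b$ expansion of $P(\{a^nx\})$ omits a given word form a set of Banach density zero.

A few remarks on the hypotheses are in order. Independence of the bases cannot be omitted, as the Cantor measure with $a=b=3$ and $P(x)=x$ shows. Periodic orbits show that atoms must be excluded. For $k\ge2$ it is necessary that no non-trivial integer combination of the $P_i$ be constant. Our condition on $P$ is stronger, and we do not know whether the necessary one suffices. The proof does not cover general smooth maps. Finally, replacing density by uniform distribution would settle Furstenberg's problem on jointly invariant measures, already for $P(x)=x$.

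We need two lemmas and one auxiliary statement. The first lemma is a form of a classical property of entropy. For a process $(Z_j)_{j\in\mathbb Z}$ write $Z^n=(Z_0,\dots,Z_{n-1})$ and $Z^-=(Z_j)_{j<0}$.

**Lemma 1.** Let $(Z_j)$ be a stationary process with finitely many values, and let $\tilde Z^-$ be a copy of $Z^-$ independent of the process. Let $C\in\mathbb N$, $\eta>0$, and let $A_n$ be measurable sets with

$$\Pr\{(Z^{Cn},\tilde Z^-)\in A_n\}=O(e^{-\eta n}).$$

Then $\Pr\{(Z^{Cn},Z^-)\in A_n\}\to0$.

*Proof of Lemma 1.* Let $h=H(Z_0\mid Z^-)$ be the entropy of the process. Then $H(Z^n)=nh+o(n)$, while the chain rule gives $H(Z^n\mid Z^-)=nh$. Hence the mutual information $I(Z^{Cn};Z^-)$ is $o(n)$.

This information is the relative entropy of the law of $(Z^{Cn},Z^-)$ with respect to that of $(Z^{Cn},\tilde Z^-)$. Let $p_n$ and $\tilde p_n$ be the masses which these laws give to $A_n$. Relative entropy does not increase on passing to the partition into $A_n$ and its complement. Therefore

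$$o(n)\ge p_n\ln(1/\tilde p_n)-\ln2\ge p_n\eta n-O(1),$$

and $p_n\to0$. $\diamond$

Next we introduce a function that detects the absence of $\varepsilon$-density. Put $e(t)=e^{2\pi it}$. Fix $\varepsilon>0$ and a real trigonometric polynomial $f$ on $\mathbb T^k$ with mean zero such that $f\ge1$ outside the open $\varepsilon$-ball about 0. One can take a Fejér mean of a continuous function of mean zero which equals 2 outside that ball. Let $\mathcal H\subset\mathbb Z^k\setminus\{0\}$ be the set of frequencies of $f$, and fix an integer $K\ge8|\mathcal H|\,\|f\|_2^2$. For a $K$-tuple $y=(y_1,\dots,y_K)$ of points of $\mathbb R^k$ or $\mathbb T^k$, set

$$\Phi(y)=\|f\|_2^2\sum_{h\in\mathcal H}\Big|\frac1K\sum_{p=1}^Ke(h\cdot y_p)\Big|^2 .\tag{4}$$

The function $\Phi$ is Lipschitz and even, and it is unchanged when all the $y_p$ are translated by the same vector. If all the $y_p$ avoid the open $\varepsilon$-ball about some $z$, then $K^{-1}\sum_pf(y_p-z)\ge1$. The Cauchy–Schwarz inequality then gives $\Phi(y)\ge1$.

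We call $q\in(\mathbb R^k)^K$ *separated* if $h\cdot(q_p-q_{p'})\ne0$ for all $h\in\mathcal H$ and $p\ne p'$.

**Lemma 2.** (i) For every compact set $\mathcal Q$ of separated tuples there is $r\in\mathbb N$ such that the closed sets

$$B_n(q)=\{t\in[1,b]:\ \Phi(b^mtq)\ge1/2\ \text{ for }0\le m\le rn\}$$

have Lebesgue measure

$$|B_n(q)|\le b\,(1-b^{-r})^n,\qquad q\in\mathcal Q,\ n\ge1 .\tag{5}$$

(ii) Let $q:[0,1]\to(\mathbb R^k)^K$ be a Lipschitz map. Let $(w_j,\theta_j)_{j\in\mathbb Z}$ be a stationary process with $w_j\in\{0,\dots,a-1\}$, $\theta_j\in[0,1)$ and $\theta_{j+1}=\{\theta_j+\log_ba\}$. Put

$$\xi=\sum_{j\ge0}w_ja^{-j-1},\qquad t=b^{\theta_0}.$$

Then the event that $q(\xi)$ is separated and $\Phi(b^mtq(\xi))\ge1$ for all $m\ge0$ has probability zero.

No independence of $\xi$ and $t$ is assumed in (ii). For a Sturmian process, $t$ may even be a function of $\xi$.

*Proof of Lemma 2.* (i) Let $\kappa>0$ be a lower bound on $\mathcal Q$ for all the numbers $|h\cdot(q_p-q_{p'})|$ with $h\in\mathcal H$, $p\ne p'$. Expanding the squares in (4), we find for any interval $I$ that

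$$\frac1{|I|}\int_I\Phi(tq)\,dt\le|\mathcal H|\,\|f\|_2^2\Big(\frac1K+\frac1{\pi\kappa|I|}\Big).$$

Choose $r_0\in\mathbb N$ so that the right side is at most $1/4$ when $|I|=b^{r_0}$. Every interval of this length then contains a point where $\Phi(tq)\le1/4$.

The functions $t\mapsto\Phi(tq)$, $q\in\mathcal Q$, have a common Lipschitz constant. So there is $r>r_0$ with the following property: if such an interval is cut into $b^r$ equal parts, then $\Phi(tq)<1/2$ throughout one of them.

Apply this to $b^{rn+r_0}I'$, where $n\ge0$ and $I'\subset[1,b]$ is a $b$-adic interval of length $b^{-rn}$. One of the $b^r$ equal parts of $I'$ is disjoint from $B_{n+1}(q)$. Induction on $n$ gives (5).

(ii) The set of $\xi$ with $q(\xi)$ separated is a countable union of compact sets. It suffices to treat the part of the event on which $\xi$ lies in one of them, say $S$. Take $r$ from (i) for $\mathcal Q=q(S)$, and take $C\in\mathbb N$ with $a^C>b^r$. For each word $U$ of length $Cn$ whose closed $a$-adic interval meets $S$, choose a point $\xi_U$ in the intersection.

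Let $U_n=(w_0,\dots,w_{Cn-1})$. On the event in question,

$$\Phi(b^mtq(\xi_{U_n}))\ge1-O(b^{rn}a^{-Cn}),\qquad 0\le m\le rn .$$

For large $n$ the event therefore implies that $t\in B_n(q(\xi_{U_n}))$.

Consider the process $Z_j=(w_j,\mathbf 1\{\theta_j<1/2\})$. Backward orbits of an irrational rotation are dense, so distinct values of $\theta_0$ give distinct pasts. Hence $t$ is a measurable function of $Z^-$. Also $\theta_0$ is uniformly distributed, so $t$ has a bounded density. If $t$ is replaced by an independent copy, then by (5) the probability that $t\in B_n(q(\xi_{U_n}))$ becomes exponentially small. By Lemma 1 the true probability tends to zero. $\diamond$

The auxiliary statement provides two nearby orbits whose magnified difference is uniformly distributed.

**Statement 3.** Let $\mu$ be a non-atomic ergodic $a$-measure, $E$ a Borel set, and $u\ne0$ a real number. There are integers $J_i\to\infty$, $m_i\ge0$ and points $y_i,y_i'\in[0,1)$ with the following properties.

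(i) For $0\le j<J_i$, the points $T^jy_i$ and $T^jy_i'$ have the same first digit, and either both or neither belong to $E$.

(ii) If $A$ is $E$ or an $a$-adic interval, then the proportion of $j<J_i$ with $T^jy_i\in A$ tends to $\mu(A)$.

(iii) The empirical distribution modulo 1 of the numbers $b^{m_i}u\,(T^jy_i-T^jy_i')$, $0\le j<J_i$, tends to the uniform one.

*Proof of Statement 3.* Fix $i$. For $J\in\mathbb N$, let $Y$ be the set of points whose first $J$ iterates visit $E$, and each $a$-adic interval of length at least $a^{-i}$, with a frequency within $1/i$ of its measure. Let $\Theta$ be the open set of $t\in(1,b)$ such that

$$\Big|\frac1J\sum_{j<J}e(ha^jt)\Big|<\frac1i,\qquad 1\le h\le i .$$

By the ergodic theorem we can choose $J=J_i\ge i$ so that $\mu(Y)>3/4$ and $|\log_b\Theta|>3/4$.

For $N$ large enough two things hold. First, for every $c>0$, more than half of the integers $0\le n<N$ satisfy $\{\log_b(ca^n)\}\in\log_b\Theta$. This is because an irrational rotation equidistributes uniformly in the starting point. Second, the set of $x$ such that $T^nx\in Y$ for more than half of these $n$ has positive measure. Since $\mu$ has no atoms, this set is infinite.

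Take $L\ge N+J$ with $|u|a^{N-L}<1$. The infinite set just described contains distinct points $x,x'$ with the same first $L$ digits and the same times of visits to $E$ before time $L$. Label them so that $c=u(x-x')>0$. Some $n<N$ satisfies both $T^nx\in Y$ and $\{\log_b(ca^n)\}\in\log_b\Theta$.

Put $y_i=T^nx$ and $y_i'=T^nx'$. Since $ca^n<1$, there is $m_i\ge0$ with $t=b^{m_i}ca^n\in\Theta$. For $j<J$ we have $b^{m_i}u\,(T^jy_i-T^jy_i')=a^jt$. Properties (i) and (ii) hold by construction, and (iii) follows from Weyl's criterion. $\diamond$

**Proof of the Theorem.**

Suppose that for some $\varepsilon>0$ none of the sets $b^mP(E)$ is $\varepsilon$-dense. With $K$ and $\Phi$ as above, we then have

$$\Phi\big(b^mP(x_1),\dots,b^mP(x_K)\big)\ge1,\qquad x_1,\dots,x_K\in E,\quad m\ge0 .\tag{6}$$

We shall show that (6) is impossible.

*Case (a).* The atomic ergodic $a$-measures are carried by the countable set of periodic points. Passing to an ergodic component, we may therefore assume that $\mu$ is ergodic and non-atomic, with $\mu(E)>0$.

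*A linear model.* Choose $u\ne0$ so that the leading coefficients of all the $P_i$ lie in $u\mathbb Z$. Let $\Lambda\subset\mathbb R$ be the additive group generated by $u$ and all the coefficients of the $P_i$. Let $M$ be the group of polynomials in an indeterminate $X$ with coefficients in $\Lambda$ and degree at most $d=\max_i\deg P_i$.

If $(c_\nu)$ is a basis of $\Lambda$, then the monomials $c_\nu X^s$, $0\le s\le d$, form a finite basis of $M$. It identifies $G=\mathrm{Hom}(M,\mathbb T)$ with a torus and $\mathrm{Hom}(M,\mathbb R)$ with its universal cover. We use the maximum norm in these coordinates.

For a digit $w$, define the endomorphism $A_w$ of $M$ by $(A_wQ)(X)=Q(aX-w)$. For $m\ge0$ and $x\in[0,1)$, define $\gamma[m,x]\in G$ by

$$\gamma[m,x](Q)=b^mQ(x)\bmod1 .$$

If $w_j$ is the first digit of $T^jx$, then the elements $\gamma_j=\gamma[m,T^jx]$ satisfy

$$\gamma_{j+1}=\gamma_j\circ A_{w_j}.\tag{7}$$

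Take $J_i,m_i,y_i,y_i'$ from Statement 3. After passing to a subsequence, we may assume that $b^{m_i}c$ has a limit $v(c)\in\mathbb T$ for every $c\in\Lambda$. We may also assume that the closures of the sets $\{\gamma[m_i,x]:x\in E\}$ converge in the Hausdorff metric to a compact set $F\subset G$. Write $\gamma(P)=(\gamma(P_1),\dots,\gamma(P_k))$. Using (6) with the exponent $m_i+m$ and letting $i\to\infty$, we obtain

$$\Phi\big(b^m\gamma^1(P),\dots,b^m\gamma^K(P)\big)\ge1,\qquad\gamma^1,\dots,\gamma^K\in F,\quad m\ge0 .\tag{8}$$

By a *trajectory* we mean a sequence $(w_j,\gamma_j)_{j\in\mathbb Z}$ which satisfies (7) and has $\gamma_j(c)=v(c)$ for all constants $c\in\Lambda$. For a trajectory put $g_j=\gamma_j(uX)$. By (7),

$$g_{j+1}=ag_j-w_jv(u).\tag{9}$$

Now take the finite sequence

$$\big(\lfloor aT^jy_i\rfloor,\ \gamma[m_i,T^jy_i],\ \gamma[m_i,T^jy_i']\big),\qquad0\le j<J_i,$$

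extend it arbitrarily to $j\in\mathbb Z$, and move the origin to a uniformly chosen integer in $[0,J_i)$. Any weak limit as $i\to\infty$ is a stationary process $(w_j,\gamma_j,\gamma_j')$. Fix one. Since (7) is a closed condition, both $(w_j,\gamma_j)$ and $(w_j,\gamma_j')$ are almost surely trajectories. Statement 3 gives three properties:

- $(w_j)$ is the two-sided digit process of $\mu$;
- $\Pr\{\gamma_0\in F,\ \gamma_0'\in F\}\ge\mu(E)$;
- $g_0-g_0'$ is uniformly distributed on $\mathbb T$.

For the second property, apply weak convergence to closed neighbourhoods of $F\times F$ and then shrink them.

*Trajectories with a common past.* Let $R\ge a$ bound the norms of all the maps $\tau\mapsto\tau\circ A_w$ on $\mathrm{Hom}(M,\mathbb R)$, and put $\rho=1/(4R)$. Partition $G$ into finitely many Borel cells such that each cell, and its image under $\gamma\mapsto\gamma(uX)$, has diameter less than $\rho$. Let $\sigma_j$ be the indicator of the event $\gamma_j,\gamma_j'\in F$, and put

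$$Z_j=(w_j,\ \sigma_j,\ \text{cell of }\gamma_j,\ \text{cell of }\gamma_j').$$

Suppose two trajectories have the same digits and cells for $0\le j<n$. The differences of their coordinates $g_j$ then have real representatives $\Delta_j$ with $|\Delta_j|<\rho$. For $j<n-1$, the number $\Delta_{j+1}-a\Delta_j$ is an integer by (9), and it has modulus less than 1, so it vanishes. Thus $|\Delta_0|\le a^{-n}$. It follows that there is a function $V_n$ of $Z^n$ such that almost surely

$$\mathrm{dist}(V_n,\ g_0-g_0')\le2a^{-n}.\tag{10}$$

We claim that the conditional law of $g_0-g_0'$ given $Z^-$ almost surely has infinite support. Otherwise, for some $L$, this support has at most $L$ points on an event of positive probability. Let $S(Z^-)$ be the support on that event, and the empty set elsewhere. By (10), the probability that

$$\mathrm{dist}(V_n,S(Z^-))\le2a^{-n}$$

is bounded away from zero. If $Z^-$ is replaced by an independent copy, this probability is at most $8La^{-n}$, by (10) and the uniform distribution of $g_0-g_0'$. This contradicts Lemma 1 and proves the claim.

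For $l\ge1$ put

$$\xi_l=\sum_{j=0}^{l-1}w_{j-l}\,a^{-j-1}.$$

These rational numbers depend only on $Z^-$. By the ergodic theorem their empirical distributions converge to $\mu$ almost surely. By the same theorem, the set $\mathcal L=\{l\ge1:\sigma_{-l}=1\}$ almost surely has a density, and the mean of this density is at least $\mu(E)$.

We can therefore fix a value of $Z^-$ such that the $\xi_l$ are distributed according to $\mu$, the set $\mathcal L$ has positive density, and the pairs of trajectories with this past give infinitely many values of $g_0-g_0'$. Then $g_0$ or $g_0'$ takes infinitely many values on these pairs. In either case we obtain $K$ trajectories, with torus coordinates $\gamma_j^1,\dots,\gamma_j^K$, such that:

- they have the same digits and cells for all $j<0$;
- $\gamma_{-l}^1,\dots,\gamma_{-l}^K\in F$ for all $l\in\mathcal L$;
- the values $\gamma_0^p(uX)$, $1\le p\le K$, are distinct.

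*The shape of the cluster in the remote past.* For $j<0$ let $\tau_j^p\in\mathrm{Hom}(M,\mathbb R)$ be the lift of $\gamma_j^p-\gamma_j^1$ with norm less than $\rho$. It vanishes on constants, because each $\tau_j^p(c_\nu)$ is an integer of modulus less than $\rho$.

For $j<-1$, the difference $\tau_{j+1}^p-\tau_j^p\circ A_{w_j}$ is an integer vector by (7). Its norm is less than $(R+1)\rho<1$, so it is zero. Put $\tau^p=\tau_{-1}^p\circ A_{w_{-1}}$. This is a lift of $\gamma_0^p-\gamma_0^1$ that vanishes on constants. In particular,

$$\tau^1(uX),\dots,\tau^K(uX)\quad\text{are distinct.}\tag{11}$$

Iterating the recurrence gives $\tau^p=\tau_{-l}^p\circ A_{w_{-l}}\circ\dots\circ A_{w_{-1}}$. The composition of operators here is the substitution $Q(X)\mapsto Q(a^l(X-\xi_l))$. Extend all the functionals $\mathbb Q$-linearly to the rational span of $M$. Since $\xi_l$ is rational, the substitution is invertible there, and

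$$\tau_{-l}^p(Q)=\tau^p\big(Q(\xi_l+a^{-l}X)\big).$$

For a monomial $cX^s\in M$ this reads

$$\tau_{-l}^p(cX^s)=\sum_{i=1}^s\binom si\xi_l^{\,s-i}a^{-li}\,\tau^p(cX^i).$$

For $Q=\sum_sb_sX^s\in M$ define the real polynomial

$$(D_pQ)(\xi)=\sum_{s\ge1}s\,\tau^p(b_sX)\,\xi^{s-1}.$$

The map $D_p$ is additive in $Q$. Put $q_p=(D_pP_1,\dots,D_pP_k)$ and $q=(q_1,\dots,q_K)$. Since $0\le\xi_l\le1$, the formula for monomials yields

$$\tau_{-l}^p(P)=a^{-l}\big(q_p(\xi_l)+O(a^{-l})\big),\qquad l\to\infty .\tag{12}$$

Let $h\in\mathcal H$. The degrees of the $P_i$ are distinct and positive, so $h\cdot P$ has a leading term $nuX^s$ with $s\ge1$ and $n$ a non-zero integer. The coefficient of $\xi^{s-1}$ in $h\cdot(q_p-q_{p'})(\xi)$ is then

$$sn\,\big(\tau^p(uX)-\tau^{p'}(uX)\big).$$

By (11) it is non-zero when $p\ne p'$. Hence *$q(\xi)$ is separated for all but finitely many $\xi$.*

*The contradiction.* Put $\theta_j=\{j\log_ba\}$ and $t_l=b^{\theta_{-l}}$. Then $t_l=b^{m(l)}a^{-l}$, where $m(l)=\lceil l\log_ba\rceil\ge0$. For $l\in\mathcal L$, apply (8) to $\gamma_{-l}^1,\dots,\gamma_{-l}^K$ with the exponent $m(l)+m$. By (12) and the translation invariance of $\Phi$,

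$$\Phi\big(b^mt_l\,(q(\xi_l)+O(a^{-l}))\big)\ge1,\qquad m\ge0 .$$

So every limit point of the sequence $(\xi_l,t_l)$, $l\in\mathcal L$, belongs to the closed set

$$B=\{(\xi,t)\in[0,1]\times[1,b]:\ \Phi(b^mtq(\xi))\ge1\text{ for all }m\ge0\}.$$

Extend the fixed past digits by $w_j=0$ for $j\ge0$. Choose $l$ uniformly from $\{1,\dots,N\}$, and take a weak limit, as $N\to\infty$, of the random sequences $(w_{j-l},\theta_{j-l})_{j\in\mathbb Z}$, regarding the $\theta_j$ as points of $\mathbb T$. The limit is a stationary process of the kind considered in Lemma 2(ii).

Its phase $\theta_0$ is uniform, so the discontinuity of $\theta\mapsto b^\theta$ at 0 is immaterial. Thus the law of its pair $(\xi,t)$ is a limit of the empirical distributions of $(\xi_l,t_l)$. Consequently $\xi$ has law $\mu$, and $\Pr\{(\xi,t)\in B\}$ is at least the density of $\mathcal L$, which is positive. Since $\mu$ has no atoms, $q(\xi)$ is almost surely separated. This contradicts Lemma 2(ii) and settles case (a).

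*Case (b).* Now $P$ is a single non-constant polynomial. For each $N$ choose a point $x_N$ satisfying (3) such that none of the points $T^jx_N$, $j<N$, is periodic with period at most $N$. This is possible because the last requirement excludes only finitely many points. Along a subsequence, the measures

$$\frac1N\sum_{j<N}\delta_{T^jx_N}$$

converge on $[0,1]$ to a measure $\mu$, and their restrictions to $E$ converge to a measure $\mu'\le\mu$. The measure $\mu'$ has mass at least $\delta$ and is carried by the closure $\overline E$ of $E$ in $[0,1]$.

The image of $\mu$ in $\mathbb T$ is an $a$-measure. Its atoms are periodic points, and its restriction to the irrationals is invariant and non-atomic. By continuity, (6) holds on $\overline E$. So, by what was proved in case (a), this restriction gives no mass to $\overline E$. It follows that $\mu'$ has an atom $x_*\in[0,1]$. Denote its mass by $2\beta$, and choose $n_0\ge1$ so that $(\alpha-1)x_*\in\mathbb Z$, where $\alpha=a^{n_0}$.

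Let $L$ be a large integer. For sufficiently large $N\ge n_0L$ in our subsequence, the set

$$S=\{0\le j<N:\ T^jx_N\in E,\quad 0<|T^jx_N-x_*|<\alpha^{-L}/L\}$$

has at least $\beta N$ elements. There are at most $2N$ progressions $\{j_0+n_0l:0\le l<L\}$ with $-n_0L<j_0<N$, and they cover each element of $S$ exactly $L$ times. One of them therefore contains at least $\beta L/2$ elements of $S$. Advancing its starting point, we may assume that $j_0\in S$.

Put $z=T^{j_0}x_N-x_*$. For $l<L$, the number $x_*+z\alpha^l$ lies in $[0,1)$ and is congruent to $T^{j_0+n_0l}x_N$ modulo 1, so the two are equal. We have found $z\ne0$ and a set $D\subset\{0,\dots,L-1\}$ such that

$$|z|\alpha^L<1/L,\qquad|D|\ge\beta L/2,\qquad x_*+z\alpha^l\in E\ \text{ for }l\in D .\tag{13}$$

Fix an integer $W\ge4K/\beta$, independent of $L$. The windows $[l,l+W)$, $-W<l<L$, cover each element of $D$ exactly $W$ times. Hence at least $\beta L/4-K$ of them contain $K$ or more elements of $D$. So there is a pattern $0\le l_1<\dots<l_K<W$ such that $l+l_1,\dots,l+l_K\in D$ for at least $2^{-W}(\beta L/4-K)$ values of $l$. Call these values *good*. We let $L\to\infty$ along a sequence on which the pattern is constant.

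Write $P(x_*+y)-P(x_*)=cy^s(1+O(y))$ with $c\ne0$ and $s\ge1$. The tuple $q=(\alpha^{sl_1},\dots,\alpha^{sl_K})$ is separated. For good $l$, (13) gives

$$P(x_*+z\alpha^{l+l_p})-P(x_*)=cz^s\alpha^{sl}\big(q_p+O(1/L)\big),\qquad 1\le p\le K .$$

For $-W<l<L$, let $t_l\in[1,b)$ be obtained from $|cz^s\alpha^{sl}|$ by multiplying by a power of $b$. The exponent is non-negative when $L$ is large. Since $\Phi$ is even and translation invariant, (6) implies for good $l$ that

$$\Phi\big(b^mt_l\,(q+O(1/L))\big)\ge1,\qquad m\ge0 .$$

Take the sets $B_n(q)$ of Lemma 2(i) for $\mathcal Q=\{q\}$. For each fixed $n$ and all large $L$, every good $l$ has $t_l\in B_n(q)$.

The numbers $\log_bt_l$ form an orbit segment of the rotation by the irrational number $sn_0\log_ba$. They become uniformly distributed as $L\to\infty$, whatever the value of $z$. Since $B_n(q)$ is closed, we conclude that

$$|\log_bB_n(q)|\ge2^{-W}\beta/4\qquad\text{for every }n .$$

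This contradicts (5). Both cases of the theorem are established. $\diamond$
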